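\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\newcommand{\bC}{{\mathbb{C}}}
\newcommand{\bN}{{\mathbb{N}}}
\newcommand{\bQ}{{\mathbb{Q}}}
\newcommand{\bR}{{\mathbb{R}}}
\newcommand{\bT}{{\mathbb{T}}}
\newcommand{\bZ}{{\mathbb{Z}}}
\newcommand{\B}{{\mathcal{B}}}
\newcommand{\D}{{\mathcal{D}}}
\newcommand{\E}{{\mathcal{E}}}
\newcommand{\K}{{\mathcal{K}}}
\newcommand{\R}{{\mathcal{R}}}
\renewcommand{\O}{{\mathcal{O}}}
\newcommand{\fm}{{\mathfrak{m}}}
\newcommand{\rC}{{\mathrm{C}}}
\newcommand{\ca}{\mathrm{C}^*}
\newcommand{\ep}{\varepsilon}
\newcommand{\mt}{\varnothing}
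\newcommand{\ol}{\overline}
\newcommand{\dr}{\operatorname{dr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\BS}{\operatorname{BS}}
\newcommand{\Lm}{\Lambda(\mathbf 1_{\mathsf k},\mathfrak m)}

\begin{document}
\title[Decomposition rank and BS semigroups]{Higher rank Baumslag-Solitar Semigroups \\ and Finite Decomposition Rank beyond Nilpotent Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the C*-algebra of the higher rank Baumslag-Solitar semigroup with positive multipliers $m_1,\ldots,m_{\mathsf k}$ has finite decomposition rank if and only if the group generated by the multipliers does not have rank 1. In particular, the C*-algebra of the group $\bZ[\frac1{pq}]\rtimes\bZ^2$ behind Furstenberg's $\times p,\times q$ conjecture has finite decomposition rank. The same dichotomy holds for totally irreducible hyperbolic actions of $\bZ^r$ by toral automorphisms, which gives a polycyclic example $\bZ^3\rtimes\bZ^2$. These groups are finitely presented and have exponential growth. This disproves the conjecture of Eckhardt and Wu that finite decomposition rank characterizes virtual nilpotence among finitely generated groups.
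\end{abstract}

\maketitle

\section{Introduction}

Higher rank Baumslag-Solitar (BS) semigroups were introduced by Valente and Yang in \cite{VY24}. One of the two classes singled out there consists of the semigroups $\Lm$, where $\fm=(m_1,\ldots,m_{\mathsf k})$. The C*-algebra $\O_{\Lm}$ is the crossed product of a solenoid by the commuting maps $\times m_1,\ldots,\times m_{\mathsf k}$. For multiplicatively independent $\fm=(p,q)$, Furstenberg's $\times p,\times q$ conjecture is a statement about its traces (\cite{BS24}). Valente and Yang find a canonical Cartan subalgebra of $\O_{\Lm}$ and propose to study this algebra further. Here we determine when it has finite decomposition rank. The answer is governed by $\times p,\times q$ rigidity, and it settles a problem about group C*-algebras.

Decomposition rank (\cite{KW04}) and nuclear dimension (\cite{WZ10}) are the two noncommutative covering dimensions used in the classification of nuclear C*-algebras. Finiteness of the first is the stronger condition: it forces every quotient to be quasidiagonal. For simple unital algebras the difference between them is understood (\cite{CETWW21}). For group C*-algebras the following is known. Eckhardt, Gillaspy and McKenney \cite{EGM19} prove that finitely generated virtually nilpotent groups have finite decomposition rank. Nuclear dimension is finite much more often: for virtually polycyclic groups by Eckhardt and Wu \cite{EW24}, and for all crossed products considered below by Hirshberg and Wu \cite{HW23}. On the other hand, many solvable groups have a representation which is not quasidiagonal (\cite{CDE13}), and so have infinite decomposition rank. Eckhardt \cite{Eck15} found groups $\bZ^3\rtimes\bZ^2$ for which this obstruction vanishes. Still, to our knowledge, no finitely generated example beyond \cite{EGM19} was known to have finite decomposition rank. Eckhardt and Wu \cite{EW24} conjecture that there is none: for a finitely generated group $G$, $\ca(G)$ should have finite decomposition rank only if $G$ is virtually nilpotent.

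We show that this conjecture is false. \textit{For positive $m_i$'s, $\O_{\Lm}$ has finite decomposition rank if and only if $\langle m_1,\ldots,m_{\mathsf k}\rangle\le\bQ^\times$ does not have rank $1$} (Theorem \ref{T:BS}). So $\bZ[\frac16]\rtimes\bZ^2$ is a counterexample. The same dichotomy holds for units in number fields (Theorem \ref{T:main}), which yields polycyclic counterexamples. We do not settle Furstenberg's conjecture on measures. What we use is his theorem on closed invariant sets.

The idea is as follows. To bound the decomposition rank of $\rC(X)\rtimes\bZ^r$, one has to replace the projection onto a large finite piece of an orbit by a projection which is almost invariant \textit{in norm}. For $r=1$ and a recurrent orbit, this is Berg's technique \cite{Berg74}. We use KK-theory to show that it can always be done after adding copies of a fixed finite dimensional representation. The point is that the number of copies is proportional to the \textit{boundary} of the piece, and not to its volume. These copies then have to be found inside the orbit itself, close to the piece. So an orbit has to visit a given open set much more than $L^{r-1}$ times in a box of side $L$. This fails in rank 1. In higher rank we deduce it from the theorems of Furstenberg and Berend, together with a lemma on packings by convex polyhedra.

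The paper is organized as follows. Section \ref{S:Pre} collects the background. The rank 1 case is dealt with in Section \ref{S:R1}. In Section \ref{S:thick} we work with general $\bZ^r$-actions. We prove the boundary estimate just mentioned (Proposition \ref{P:cut}), introduce thick actions, and bound their decomposition rank (Theorem \ref{T:crit}). In Section \ref{S:Rr} we show that our higher rank actions are thick (Proposition \ref{P:thick}) and derive the main results.

\subsection*{Notation and Conventions}
We equip $\bZ^r\subset\bR^r$ with the $\ell^\infty$-norm, and put $B_L:=\bZ^r\cap[-L,L]^r$. For $E\subseteq\bZ^r$ and $R\in\bN$, let
\[
\partial E:=(E+B_1)\setminus E\quad\text{and}\quad \partial_RE:=\partial E+B_R .
\]
Bounded functions on $\bZ^r$, such as the indicator $1_E$, act on $\ell^2:=\ell^2(\bZ^r)$ by multiplication. An action of $\bZ^r$ is written as $n\cdot x$. A point is \textit{periodic} if its orbit is finite. All representations of unital C*-algebras are unital, and c.p.c.\ stands for completely positive and contractive.

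\section{Preliminaries}
\label{S:Pre}

\subsection{Higher rank BS semigroups and arithmetic pairs}
\label{SS:pairs}

Let $\fm=(m_1,\ldots,m_{\mathsf k})$ consist of positive integers, and let $M:=m_1\cdots m_{\mathsf k}$. The rank $\mathsf k$ BS semigroup $\Lm$ is the self-similar $\mathsf k$-graph over $\bZ=\langle a\rangle$ with one vertex, one edge $\mathbf x_i$ of each color, and restrictions $a|_{\mathbf x_i}=a^{m_i}$. By \cite[Section 4]{VY24}, $\O_{\Lm}$ is the C*-algebra of the group
\begin{align}
\label{E:G}
\langle a,\mathbf x_1,\ldots,\mathbf x_{\mathsf k}:\ \mathbf x_i\mathbf x_j=\mathbf x_j\mathbf x_i,\ a\mathbf x_i=\mathbf x_ia^{m_i}\rangle\cong\bZ[\tfrac1M]\rtimes\bZ^{\mathsf k}.
\end{align}
The group $\Gamma_\fm:=\langle m_1,\ldots,m_{\mathsf k}\rangle\le\bQ^\times$ is free abelian, say of rank $r$. The surjection $\bZ^{\mathsf k}\to\Gamma_\fm$ splits, so
\begin{align}
\label{E:split}
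\O_{\Lm}\cong\ca(\bZ[\tfrac1M]\rtimes\Gamma_\fm)\otimes\rC(\bT^{\mathsf k-r}).
\end{align}
We treat these groups together with their polycyclic analogues.

\begin{defn}
\label{D:pair}
An \textit{arithmetic pair} $(\R,\Gamma)$, with its field $K$ and its set of places $S$, is one of the following.
\begin{itemize}
\item[(I)] $K=\bQ$, $\R=\bZ[\frac1M]$ and $\Gamma=\Gamma_\fm$ with $M>1$. The set $S$ consists of $\infty$ and the primes dividing $M$.
\item[(II)] $K$ is a number field, $\R$ is its ring of integers, $S$ is its set of archimedean places, and $\Gamma\le\R^\times$ is torsion-free. We require that some $\gamma\in\Gamma$ has $\bQ(\gamma^n)=K$ for all $n\ge1$ (total irreducibility), and that for each $v\in S$ some $\gamma\in\Gamma$ has $|\gamma|_v\ne1$ (hyperbolicity).
\end{itemize}
The \textit{rank} of the pair is the rank $r\ge1$ of $\Gamma$.
\end{defn}

Fix an isomorphism $\bZ^r\to\Gamma$, $n\mapsto\gamma^n$. Then $\ca(\R\rtimes\Gamma)\cong\rC(X)\rtimes\bZ^r$, where $X=\widehat\R$ and $n\cdot x=\gamma^nx$. Concretely,
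\[
X=K_S/\mathfrak a,\qquad K_S:=\prod_{v\in S}K_v,
\]
where $\mathfrak a=\R$ in case (I), and $\mathfrak a$ is the inverse different in case (II). So $X$ is a solenoid or a torus, of dimension $[K:\bQ]$. We record three standard facts.

\begin{itemize}
\item[(A1)] Every nonzero ideal of $\R$ has finite index. So each $0\ne n\in\bZ^r$ fixes finitely many points of $X$, and $X[b]:=\{x:bx=0\}$ is finite for each integer $b\ge1$. Hence the periodic points are exactly the torsion points. They are dense, as $\bigcap_b b\R=0$.

\item[(A2)] Normalize the absolute values so that the product formula holds. Then $\prod_{v\in S}|\xi|_v$ is bounded away from $0$ on $\mathfrak a\setminus\{0\}$. The linear functionals $\chi_v$ on $\bR^r$ given by $\chi_v(n)=\log|\gamma^n|_v$ ($v\in S$) are nonzero and add up to $0$. They span the dual of $\bR^r$, because the logarithmic embedding of the $S$-units has finite kernel and discrete image.

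\item[(A3)] $K_*(\rC(X)\rtimes\bZ^r)$ is finitely generated. This follows by iterating the Pimsner-Voiculescu sequence. For a torus it is immediate. For a solenoid, $K_0(\rC(X))=\bZ$ and $K_1(\rC(X))=\R$. The first generator $\gamma$ acts on $\R$ in such a way that $1-\gamma$ is injective with finite cokernel. So the K-groups are finitely generated from the first step on.
\end{itemize}

\begin{thm}[Furstenberg \cite{Fur67}, Berend \cite{Ber83}]
\label{T:FB}
For an arithmetic pair of rank $r\ge2$, every proper closed invariant subset of $X$ is finite.
\end{thm}

In case (I), \cite{Fur67} proves this for the semigroup generated by the $m_i$'s acting on $\bT$. To pass to $X=\varprojlim(\bT,\times M)$, note that a closed invariant subset of $X$ has the same image in every coordinate. If the image is finite, so is the subset. If the image is $\bT$, the subset is $X$.

\subsection{Decomposition rank}
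\label{SS:dr}

A completely positive map has \textit{order zero} if it preserves orthogonality of positive elements. A C*-algebra $A$ has \textit{decomposition rank} $\dr A\le d$ if the following holds (\cite{KW04}). For every finite $F\subset A$ and $\ep>0$, there are a finite dimensional C*-algebra $\D=\D^{(0)}\oplus\cdots\oplus\D^{(d)}$ and c.p.c.\ maps $\psi:A\to\D$ and $\varphi:\D\to A$, such that each $\varphi|_{\D^{(l)}}$ has order zero and $\|\varphi\psi(a)-a\|<\ep$ for $a\in F$. We refer to the summands $\D^{(l)}$ as \textit{colors}.

The difference from nuclear dimension is that $\varphi$ itself has to be contractive. If $\psi$ is unital and $1\in F$, then $\|\varphi\|\le1+\ep$ automatically, and we can rescale $\varphi$. So it is enough to find approximations with $\psi$ unital.

Decomposition rank does not increase under quotients, and finite decomposition rank is preserved by tensoring with $\rC(\bT)$. An algebra with finite decomposition rank is quasidiagonal, so it has no infinite projection (\cite{KW04}). A c.p.c.\ order zero map from a finite dimensional C*-algebra into a quotient lifts to a c.p.c.\ order zero map (\cite{Win09}). Finally, every open cover of a compact metrizable space of dimension $d$ has a finite open refinement which splits into $d+1$ families of pairwise disjoint sets (\cite{KW04}).

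\subsection{Orbit representations}

Let $\bZ^r$ act on a compact metrizable space $X$, and let $A=\rC(X)\rtimes\bZ^r$, with canonical unitaries $u_m$. For $x\in X$, define $\pi_x:A\to\B(\ell^2)$ by
\[
\pi_x(f)\delta_n=f(n\cdot x)\delta_n,\qquad\pi_x(u_m)\delta_n=\delta_{n+m}.
\]
If $\lambda_n$ denotes translation by $n$ on $\ell^2$, then $\pi_x(a)\lambda_n=\lambda_n\pi_{n\cdot x}(a)$. Also $\|\pi_x(a)\delta_n\|^2=\Phi(a^*a)(n\cdot x)$, where $\Phi:A\to\rC(X)$ is the canonical faithful conditional expectation. This has two consequences.

First, suppose that $\{n:n\cdot x\in U\}$ is infinite for every nonempty open set $U$. Then $\pi_x(a)$ is compact only for $a=0$.

Second, suppose that the periodic points are dense. Then their orbit representations separate the elements of $A$. For a finite orbit $P$ one has $\rC(P)\rtimes\bZ^r\cong M_{|P|}(\rC(\bT^r))$. So $A$ is residually finite dimensional.

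\subsection{Some KK-theory}

Let $A$ be separable, unital and nuclear, and let $J$ be $\sigma$-unital. A \textit{cycle} for $KK^1(A,J)$ is a triple $(\E,\Pi,T)$. Here $\E$ is a countably generated Hilbert $J$-module, $\Pi$ is a representation of $A$ on $\E$, and $T$ is a self-adjoint operator such that $T^2-T$ and all $[T,\Pi(a)]$ lie in $\K(\E)$. The cycle is \textit{degenerate} if these operators vanish. An \textit{operator homotopy} is a norm continuous path of operators $T$ giving cycles. We need the following results.

\begin{itemize}
\item[(K1)] If a cycle has class $0$, then its direct sum with some degenerate cycle is operator homotopic to a degenerate cycle (\cite[Theorem 18.5.3]{Bla98}).

\item[(K2)] If $A=\rC(X)\rtimes\bZ^r$, then the UCT (\cite{RS87}) gives an exact sequence, natural in $J$,
\[
0\to\bigoplus_{i=0,1}\operatorname{Ext}(K_i(A),K_i(J))\to KK^1(A,J)\to\bigoplus_{i=0,1}\operatorname{Hom}(K_i(A),K_{1-i}(J))\to0 .
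\]

\item[(K3)] Let $\sigma$ be an infinite multiple of a faithful representation of $A$, acting on a separable Hilbert space $H$. Consider $\sigma\otimes1$ on $H\otimes J$. For every representation $\Pi$ of $A$ on a countably generated Hilbert $J$-module, $\Pi\oplus(\sigma\otimes1)$ is approximately unitarily equivalent to $\sigma\otimes1$. This is Kasparov's version of Voiculescu's theorem, combined with his stabilization theorem (\cite{Kas80}).
\end{itemize}

\section{Rank 1 case: infinite decomposition rank}
\label{S:R1}

The obstruction in rank 1 is of a well-known kind (cf.\ \cite{CDE13, Eck15}). We include it because it shows what has to be overcome in higher rank.

\begin{prop}
\label{P:rank1}
If $(\R,\Gamma)$ is an arithmetic pair of rank $1$, then $\dr\ca(\R\rtimes\Gamma)=\infty$.
\end{prop}

\begin{proof}
Let $\Gamma=\langle\gamma\rangle$. Then $|\gamma|_v\ne1$ for all $v\in S$. Pick $\xi\in K\setminus\mathfrak a$. Its image $z\in X$ is a nonzero periodic point. Define $y\in K_S$ by $y_v=\xi$ if $|\gamma|_v>1$ and $y_v=0$ otherwise, and let $x\in X$ be its image. As $n\to+\infty$, we have $\gamma^{-n}y\to0$ and $\gamma^n(y-\xi)\to0$. So $x$ is not periodic, and its orbit closure $Y$ is the disjoint union of the compact sets
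\[
C:=\{\gamma^nx:n\ge0\}\cup\Gamma z\quad\text{and}\quad\{\gamma^nx:n<0\}\cup\{0\}.
\]
Since $\gamma C=C\setminus\{x\}$, the projection $1_C$ is infinite in the quotient $\rC(Y)\rtimes\bZ$.
\end{proof}

\section{Thick actions and their decomposition rank}
\label{S:thick}

Throughout this section, $\bZ^r$ acts on a compact metrizable space $X$, and $A:=\rC(X)\rtimes\bZ^r$. We assume that
\[
\text{the periodic points are dense in $X$, and $K_*(A)$ is finitely generated.}
\tag{\dag}
\]

\subsection{Cutting an orbit}

The first lemma is a patching argument with a quasicentral approximate unit, of a type which is standard in KK-theory.

\begin{lem}
\label{L:patch}
Let $(\E,\Pi,p)$ be a cycle, with $p$ a projection, which is operator homotopic to a degenerate cycle. Then, for every finite $F\subset A$ and $\ep>0$, there is a projection $q\in p+\K(\E)$ such that $\|[q,\Pi(a)]\|<\ep$ for $a\in F$.
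\end{lem}

\begin{proof}
Choose operators $T_0,\ldots,T_s=p$ ($s\ge1$) on the homotopy, with $T_0$ degenerate and $\|T_{i+1}-T_i\|\le\frac12$. Let $c_0,\ldots,c_s$ be the piecewise linear partition of unity on $[0,1]$ in which $c_i$ peaks at $1-i/s$. Let $h$ run through an approximate unit of $\K(\E)$ which is quasicentral for $\Pi(A)$ and the $T_i$'s. Put
\[
T_h:=\sum_{i=0}^s c_i(h)^{1/2}\,T_i\,c_i(h)^{1/2}.
\]
Since $c_s(0)=1$, we have $T_h\in p+\K(\E)$.

For $i\ge1$ we have $c_i(1)=0$, so $c_i(h)b\to0$ for every $b\in\K(\E)$. As $T_0$ is degenerate, both $c_i(h)[T_i,\Pi(a)]$ and $c_i(h)(T_i^2-T_i)$ tend to $0$ for every $i\ge0$. Hence $[T_h,\Pi(a)]\to0$, and
\[
T_h^2-T_h=\sum_{i,j}c_i(h)c_j(h)T_i(T_j-T_i)+o(1)=-\sum_{i<s}c_i(h)c_{i+1}(h)(T_{i+1}-T_i)^2+o(1).
\]
Since $\sum_i c_ic_{i+1}\le\frac14$, we get $\limsup\|T_h^2-T_h\|\le\frac1{16}$. So the spectrum of $T_h$ eventually avoids a fixed neighborhood of $\frac12$. The spectral projection $q$ of $T_h$ for $(\frac12,\infty)$ is as required, once $h$ is far enough along.
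\end{proof}

The next proposition is in the spirit of the stable uniqueness theorems of Dadarlat and Eilers \cite{DE01}. What matters is that the multiplicity of $\rho$ is at most a constant times $|\partial E|$.

\begin{prop}
\label{P:cut}
For every finite $F\subset A$ and $\ep>0$, there are $R\in\bN$ and a finite dimensional representation $\rho:A\to\B(H_\rho)$ with the following property. For every $x\in X$ and every nonempty finite $E\subset\bZ^r$, there is a projection $q$ on $\ell^2\oplus(H_\rho\otimes\ell^2(\partial_RE))$ such that
\begin{itemize}
\item[(i)] $q$ coincides with $1_E$ on $\ell^2(\bZ^r\setminus\partial_RE)\subset\ell^2$;
\item[(ii)] $\|[q,\pi_x(a)\oplus(\rho(a)\otimes1)]\|<\ep$ for $a\in F$.
\end{itemize}
\end{prop}

\begin{proof}
By ($\dag$), $A$ has a faithful representation $\sigma=\bigoplus_{i\ge1}\sigma_i$ on a Hilbert space $H$, where each $\sigma_i$ is finite dimensional and is repeated infinitely often. Let $\rho_R:=\sigma_1\oplus\cdots\oplus\sigma_R$, acting on $H_R\subset H$. We claim that $R$ and $\rho=\rho_R\oplus\rho_R$ work for some $R$. Suppose not. For each $j\ge1$, choose $(x_j,E_j)$ for which the choice $R=j$ fails.

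\smallskip
\textit{Step 1: a cycle.} In $\B:=\prod_j\B(\ell^2)$, put
\[
\pi:=(\pi_{x_j})_j,\quad p:=(1_{E_j})_j,\quad e_R:=(1_{\partial_RE_j})_j,\quad e'_R:=(1_{E_j+B_R})_j .
\]
Consider the $\sigma$-unital C*-algebras
\[
J:=\ol{\textstyle\bigcup_R e_R\B e_R}\ \subseteq\ J':=\ol{\textstyle\bigcup_R e'_R\B e'_R}.
\]
Both are preserved under multiplication by $p$ and by $\pi(A)$. The projection $p$ commutes with $\pi(\rC(X))$, and $[p,\pi(u_m)]\in e_1\B e_1$ for $m\in B_1$. Hence $[p,\pi(A)]\subset J$, and $(J,\pi,p)$ is a cycle. Let $\alpha\in KK^1(A,J)$ be its class.

\smallskip
\textit{Step 2: $\alpha=0$.} Let $\iota:J\to J'$ be the inclusion. Then $\iota_*\alpha$ is the class of $(\ol{JJ'},\pi,p)$. The elements of $J$ act as compact operators on the Hilbert $\rC([0,1],J')$-module
\[
\{\xi\in\rC([0,1],J'):\xi(0)\in\ol{JJ'}\}.
\]
So this module gives a homotopy from $(\ol{JJ'},\pi,p)$ to $(J',\pi,p)$. The latter cycle has class $0$, because $p\in J'$. Thus $\iota_*\alpha=0$.

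The algebras $e_R\B e_R$ and $e'_R\B e'_R$ are products of matrix algebras, whose sizes are $O(|\partial E_j|)$ and $O(|E_j|)$ for each fixed $R$. By continuity of K-theory, $K_1(J)=K_1(J')=0$, and $K_0(\iota)$ is the inclusion
\[
\Big\{(z_j)\in\prod_j\bZ: z_j=O(|\partial E_j|)\Big\}\subseteq\Big\{(z_j)\in\prod_j\bZ: z_j=O(|E_j|)\Big\}.
\]
So $\iota$ induces an injection on the Hom terms in (K2). The cokernel of $K_0(\iota)$ is torsion-free. Therefore $K_0(J)/mK_0(J)\to K_0(J')/mK_0(J')$ is injective for every $m\ge1$. As $K_0(A)$ is a finite direct sum of cyclic groups, $\iota$ induces an injection on the Ext terms too. Hence $\iota_*$ is injective on $KK^1(A,J)$, and $\alpha=0$.

\smallskip
\textit{Step 3: absorption.} By (K1), there are representations $\Pi_\pm$ on countably generated Hilbert $J$-modules such that $(\pi\oplus\Pi_+\oplus\Pi_-,\,p\oplus1\oplus0)$ is operator homotopic to a degenerate cycle. This remains true after adding $\sigma\otimes1$ to both $\Pi_+$ and $\Pi_-$. Apply Lemma \ref{L:patch}. Then conjugate by a unitary $1\oplus w_+\oplus w_-$, with $w_\pm$ provided by (K3). We obtain a projection $q'$ on
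\[
\E:=J\oplus(H\otimes J)\oplus(H\otimes J)
\]
such that, with $\tilde p:=p\oplus1\oplus0$ and $\tilde\pi:=\pi\oplus(\sigma\otimes1)\oplus(\sigma\otimes1)$,
\[
q'-\tilde p\in\K(\E)\quad\text{and}\quad\|[q',\tilde\pi(a)]\|<\ep/2\quad(a\in F).
\]

\smallskip
\textit{Step 4: truncation.} The projections $f_R:=e_R\oplus(1_{H_R}\otimes e_R)\oplus(1_{H_R}\otimes e_R)$ commute with $\tilde p$ and form an approximate unit of $\K(\E)$. So $\tilde p+f_R(q'-\tilde p)f_R\to q'$. For a large $R$, functional calculus gives a projection $q''$ such that
\[
q''(1-f_R)=\tilde p(1-f_R)\quad\text{and}\quad\|[q'',\tilde\pi(a)]\|<\ep\quad(a\in F).
\]
Evaluate at the $j$-th coordinate. Then $q''$ and $\tilde\pi$ act on $\ell^2\oplus(H\otimes\ell^2)\oplus(H\otimes\ell^2)$, and the subspace $\ell^2\oplus((H_R\oplus H_R)\otimes\ell^2(\partial_RE_j))$ reduces both of them. The restriction of $q''$ to this subspace satisfies (i) and (ii) for $(x_j,E_j)$. Taking $j=R$ gives a contradiction.
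\end{proof}

\subsection{Thick actions}

We now look for the extra copies of $\rho$ inside $\pi_x$.

\begin{defn}
\label{D:thick}
The action is \textit{thick} if, for every nonempty open $U\subseteq X$, there is a finite invariant set $P\subseteq X$ with the following property. Given an open set $O\supseteq P$ and $C>0$, for all sufficiently large $L$ one has
\[
\big|\{n\in(E+B_L)\setminus E:\ n\cdot x\in U\}\big|\ge CL^{r-1}
\]
for all $x\in X$ and all finite $E\subset\bZ^r$ with $E\cdot x\not\subseteq O$.
\end{defn}

\begin{eg}[\textsf{A finite orbit}]
\label{eg:finite}
A single finite orbit satisfies ($\dag$). It is thick, with $P=\mt$. Indeed, if $E\ne\mt$ is finite, then $(E+B_L)\setminus E$ contains a lattice cube with $L^r$ points.
\end{eg}

\begin{prop}
\label{P:local}
Suppose that the action is thick, and that $X$ is either uncountable or a single finite orbit. Let $F\subset A$ be finite, $\ep>0$ and $1\le\kappa\in\bN$. Then the following holds for all sufficiently large $L$. For every $x\in X$ and $E\subseteq B_{\kappa L}$, there is a projection $q$ on $\ell^2$ such that
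\[
1_E\le q\le1_{E+B_L}\quad\text{and}\quad\|[q,\pi_x(a)]\|\le3\ep\quad(a\in F).
\]
\end{prop}

\begin{proof}
As $\ep$ is arbitrary, it suffices to treat generators. So assume that $F=F^*$ and $F\subset\rC(X)\cup\{u_m:m\in B_1\}$. We may also assume that $E\ne\mt$. Let $R$ and $\rho$ be given by Proposition \ref{P:cut}.

Apply Definition \ref{D:thick} to the members of a countable base, with the set $\{0\}\subset\bZ^r$. We find a point $x_0$ whose orbit visits every nonempty open set infinitely often. Then $\pi_{x_0}$ is faithful and its range contains no nonzero compact operator. By Voiculescu's theorem (\cite{Voi76}), $\pi_{x_0}\oplus\rho$ is approximately unitarily equivalent to $\pi_{x_0}$. After a small perturbation, we get $R_0\in\bN$ and an isometry $V_0:H_\rho\to\ell^2(B_{R_0})$ such that
\begin{align}
\label{E:V0}
\|\pi_y(a)V_0-V_0\rho(a)\|<\ep\quad(a\in F)
\end{align}
for $y=x_0$. The set $U$ of all $y$ satisfying \eqref{E:V0} is open. Let $P$ be given by Definition \ref{D:thick} for this $U$.

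Put $\ep':=\ep/(2\kappa+1)^r$. Choose pairwise disjoint open neighborhoods $O_z$ of the points $z\in P$, so small that
\begin{itemize}
\item $|f-f(z)|<\ep'$ on $O_z$, for all $f\in F\cap\rC(X)$;
\item if $m\in B_1$ and $m\cdot O_z$ meets $O_{z'}$, then $z'=m\cdot z$.
\end{itemize}
Let $O:=\bigcup_{z\in P}O_z$ and $l:=\lfloor L/5\rfloor$. For large $L$ we have $E\subseteq B_{6\kappa l}$. The constants $C_1,C_2$ below do not depend on $L$, $x$ or $E$.

\smallskip
\textit{Case (a): $(E+B_{3l})\cdot x\not\subseteq O$.} The sets $\partial(E+B_t)$, $l\le t<2l$, are pairwise disjoint subsets of $B_{(6\kappa+2)l}$. So one of the sets $E':=E+B_t$ has $|\partial E'|\le C_1l^{r-1}$. Then $\nu:=|\partial_RE'|\le C_2l^{r-1}$. Proposition \ref{P:cut}, applied to $E'$, gives a projection $q'$ on $\ell^2\oplus H_\rho^{\oplus\nu}$ which commutes up to $\ep$ with $\Pi(a):=\pi_x(a)\oplus\rho(a)^{\oplus\nu}$ for $a\in F$. If $l\ge R$, then
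\begin{align}
\label{E:q'}
1_E\oplus0\le q'\le1_{E+B_{2l+R}}\oplus1 .
\end{align}

We now use thickness for the set $E+B_{3l}$, with $C=C_2|B_{2R_0+2}|$. For large $l$, a greedy choice gives $n_1,\ldots,n_\nu\in(E+B_{4l})\setminus(E+B_{3l})$, at mutual distances greater than $2R_0+2$, with $n_i\cdot x\in U$. Define
\[
V:H_\rho^{\oplus\nu}\to\ell^2,\qquad V(\zeta_1,\ldots,\zeta_\nu):=\sum_i\lambda_{n_i}V_0\zeta_i .
\]
This is an isometry. For $a\in F$, the operators $\lambda_{n_i}(\pi_{n_i\cdot x}(a)V_0-V_0\rho(a))$ have their ranges in the mutually orthogonal spaces $\ell^2(n_i+B_{R_0+1})$. So \eqref{E:V0} gives $\|\pi_x(a)V-V\rho(a)^{\oplus\nu}\|<\ep$.

Put $W(\xi,\zeta):=\xi+V\zeta$. Then $\|W\|\le2$ and $\|\pi_x(a)W-W\Pi(a)\|<\ep$ for $a\in F$. If $l\ge R+R_0$, the range of $V$ lies in $\ell^2((E+B_{5l})\setminus(E+B_{2l+R}))$. By \eqref{E:q'}, $W$ is isometric on the range of $q'$. So $q:=Wq'W^*$ is a projection with $1_E\le q\le1_{E+B_L}$. For $a\in F$,
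\[
\|\pi_x(a)Wq'-Wq'\Pi(a)q'\|\le3\ep,\quad\text{and so}\quad\|(1-q)\pi_x(a)q\|\le3\ep .
\]
Since $F=F^*$, we get $\|[q,\pi_x(a)]\|\le3\ep$.

If $X$ is a single finite orbit, we can take $P=O=\mt$. So the proposition is now proved for finite orbits.

\smallskip
\textit{Case (b): $(E+B_{3l})\cdot x\subseteq O$.} Call two lattice points adjacent if their distance is $1$, and let $Y$ be a connected component of $E+B_{3l}$. Then $Y=(E\cap Y)+B_{3l}$. Comparing volumes shows that there are at most $(2\kappa+1)^r$ components. By the choice of the $O_z$'s, there is $z\in P$ such that $n\cdot x\in O_{n\cdot z}$ for all $n\in Y$.

Apply the proposition to the finite orbit of $z$, with $\ep'$, $2\kappa$, $3l$ in place of $\ep$, $\kappa$, $L$. For large $l$, we get a projection $q_Y$ with $1_{E\cap Y}\le q_Y\le1_Y$ and $\|[q_Y,\pi_z(a)]\|\le\ep'$ for $a\in F$ (use the tolerance $\ep'/3$). The representations $\pi_x$ and $\pi_z$ agree on the $u_m$'s. For $f\in F\cap\rC(X)$, the diagonal operators $\pi_x(f)$ and $\pi_z(f)$ differ by at most $\ep'$ on $\ell^2(Y)$. Hence $\|[q_Y,\pi_x(a)]\|\le3\ep'$ for $a\in F$, and $q:=\sum_Yq_Y$ is as required.
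\end{proof}

\begin{cor}
\label{C:stair}
Keep the assumptions of Proposition \ref{P:local}. Let $F\subset A$ be finite and $\ep>0$. Then the following holds for all sufficiently large $N$. For every $x\in X$ and every $\frac2N$-Lipschitz function $\eta:\bZ^r\to[0,1]$ supported in $B_{2N}$, there are finitely many mutually orthogonal nonzero projections $p_i\le1_{B_{2N}}$ and numbers $\beta_i\in[0,1]$ such that
\[
\Big\|\eta\,\pi_x(a)-\sum_i\beta_i\,p_i\pi_x(a)p_i\Big\|<\ep\quad(a\in F).
\]
\end{cor}

\begin{proof}
We may assume that $F$ consists of contractions. Fix an integer $s>4/\ep$. Put $L:=\lfloor N/(2s)\rfloor$ and $E_i:=\{n:\eta(n)\ge i/s\}$ for $1\le i\le s$. Then $E_{i+1}+B_L\subseteq E_i\subseteq B_{8sL}$ when $N\ge2s$. For large $N$, Proposition \ref{P:local} gives projections $q_1,\ldots,q_{s-1}$ with
\[
1_{E_{i+1}}\le q_i\le1_{E_i}\quad\text{and}\quad\|[q_i,\pi_x(a)]\|\le s^{-2}\quad(a\in F).
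\]
Let $q_s:=0$, $p_i:=q_i-q_{i+1}$ and $\beta_i:=i/s$. The $p_i$'s are mutually orthogonal projections, and $\sum_i\beta_ip_i=\frac1s\sum_iq_i$. The projections $1_{E_i}-q_i$ are mutually orthogonal too, and $\|\eta-\frac1s\sum_i1_{E_i}\|\le\frac1s$. So $\|\eta-\sum_i\beta_ip_i\|\le\frac2s$. Finally, $\|p_i\pi_x(a)(1-p_i)\|\le2s^{-2}$ for each $i$. The total error is at most $\frac4s<\ep$. Discard the $p_i$'s which are zero.
\end{proof}

\subsection{Towers}

The next lemma is a variant of the marker lemma of Szab\'o \cite{Sza15}. Its short proof is the induction on dimension used by Kasprowski and R\"uping \cite{KR17}.

\begin{lem}
\label{L:marker}
Let $B=B_L$ for some $L$. Let $Y\subseteq X$ be a compact set of dimension at most $d$, no point of which is fixed by a nonzero element of $B$. Then there are open sets $V_0,\ldots,V_d\subseteq X$ such that $Y\subseteq\bigcup_jB\cdot V_j$, and $V_j\cap n\cdot V_j=\mt$ for all $j$ and all $0\ne n\in B$.
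\end{lem}

\begin{proof}
We argue by induction, starting from $d=-1$, where $Y=\mt$. The set $Y^*:=\bZ^r\cdot Y$ has dimension at most $d$ by the countable sum theorem. By the separation theorem for subspaces (see \cite[Section 1.5]{Eng95} for both), $Y$ can be covered by open sets $W_1,\ldots,W_s$ such that $W_i\cap n\cdot W_i=\mt$ for $0\ne n\in B$, and the topological boundary of each $W_i$ meets $Y^*$ in a set of dimension at most $d-1$. Define
\[
W_i':=W_i\setminus\bigcup_{i'<i}B\cdot\ol{W_{i'}'}\quad\text{and}\quad V_d:=\bigcup_iW_i' .
\]
Then $V_d$ is open, $V_d\cap n\cdot V_d=\mt$ for $0\ne n\in B$, and $Y\subseteq B\cdot\ol{V_d}$. The compact set $Y\setminus B\cdot V_d$ is covered by finitely many translates of the boundaries of the $W_i$'s. So its dimension is at most $d-1$, and the inductive assumption applies to it.
\end{proof}

We can now assemble the approximations. The use of towers is familiar from nuclear dimension estimates (\cite{Sza15, HW23}). Corollary \ref{C:stair} is what allows us to make $\psi$ unital.

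\begin{thm}
\label{T:crit}
Let $\bZ^r$ act on an uncountable compact metrizable space $X$ of dimension $d<\infty$. Suppose that the action is thick and satisfies $(\dag)$, and that each $0\ne n\in\bZ^r$ fixes finitely many points. Then
\[
\dr(\rC(X)\rtimes\bZ^r)\le r+6^r(d+1)^2 .
\]
\end{thm}

\begin{proof}
Fix $\ep>0$ and a finite set $F\ni1$ of elements of the form $fu_m$ with $f\in\rC(X)$. Take $N$ as in Corollary \ref{C:stair}, so large that all these $m$'s lie in $B_N$. Let $P$ be the finite invariant set of points which are fixed by some nonzero element of $B_{6N}$. Call $t\in\rC(X)$ \textit{$c$-flat} if $n\mapsto t(n\cdot x)$ is $c$-Lipschitz for every $x$.

\smallskip
\textit{Step 1: near $P$.} If $P=\mt$, put $t_0:=0$ and skip this step. Let $a\mapsto\bar a$ be the quotient map from $A$ onto $A_P:=\rC(P)\rtimes\bZ^r$. This is a finite direct sum of matrix algebras over $\rC(\bT^r)$. Point evaluations and a partition of unity on $\bT^r$ give c.p.c.\ maps $\bar\psi:A_P\to\D_0$ and $\bar\varphi:\D_0\to A_P$ with $r+1$ colors, such that $\bar\psi$ is unital and $\|\bar\varphi\bar\psi(\bar a)-\bar a\|<\ep$ for $a\in F$.

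For $i\ge1$, choose a continuous $\frac1i$-flat function $t^{(i)}:X\to[0,1]$ which equals $1$ near $P$ and is supported within distance $\frac1i$ of $P$. For instance, take $t^{(i)}(x)=\max_{n\in B_i}(1-|n|/i)g(n\cdot x)$, where $g$ is a bump function on a small enough neighborhood of $P$. In $A_\infty:=\ell^\infty(\bN,A)/c_0(\bN,A)$, the element $t=(t^{(i)})_i$ commutes with $A$ and annihilates $\rC_0(X\setminus P)\rtimes\bZ^r$. So $\bar a\mapsto ta$ is a c.p.c.\ order zero map $A_P\to A_\infty$. Compose it with $\bar\varphi$, lift each color to an order zero map into $\ell^\infty(\bN,A)$, and evaluate at a large index $i\ge N$. We obtain a $\frac1N$-flat function $t_0:=t^{(i)}$ and a completely positive map $\varphi_0:\D_0\to A$, of order zero on each color, such that
\begin{align}
\label{E:zero}
\|\varphi_0\psi_0(a)-t_0a\|<2\ep\quad(a\in F),\qquad\text{where }\psi_0(a):=\bar\psi(\bar a).
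\end{align}

\smallskip
\textit{Step 2: a partition of unity.} The closure $Y$ of $\{t_0<1\}$ is disjoint from $P$. Apply Lemma \ref{L:marker} to $Y$ and $B_{6N}$, and cover $B_{6N}$ by $6^r$ translates of $B_N$. This gives $\tau:=6^r(d+1)$ open sets $V_1,\ldots,V_\tau$ with $Y\subseteq\bigcup_jB_N\cdot V_j$, such that for each $j$ the sets $n\cdot V_j$ ($n\in B_{3N}$) are pairwise disjoint. Choose $g_j\in\rC_c(V_j)$ with $0\le g_j\le1$ and $Y\subseteq\bigcup_jB_N\cdot\{g_j=1\}$. Let $\theta:\bZ^r\to[0,1]$ be $\frac1N$-Lipschitz, equal to $1$ on $B_N$ and supported in $B_{2N}$. The functions
\[
t_j(x):=\sum_n\theta(n)\,g_j((-n)\cdot x)\quad(1\le j\le\tau)
\]
take values in $[0,1]$ and are $\frac1N$-flat, and $\max(t_0,\ldots,t_\tau)=1$. Put
\[
h_0:=t_0\quad\text{and}\quad h_j:=\max(t_0,\ldots,t_j)-\max(t_0,\ldots,t_{j-1})\quad(1\le j\le\tau).
\]
Then $\sum_{j=0}^\tau h_j=1$, each $h_j$ is $\frac2N$-flat, and $0\le h_j\le t_j$.

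\smallskip
\textit{Step 3: on a tower.} Fix $1\le j\le\tau$. By disjointness of the levels, there is a $*$-homomorphism
\[
\Theta:\rC_0(V_j)\otimes\B(\ell^2(B_{3N}))\to A,\qquad g\otimes e_{n,n'}\mapsto u_ngu_{n'}^* .
\]
For $x\in V_j$, let $\eta_x(n):=h_j(n\cdot x)$ if $n\in B_{3N}$, and $\eta_x(n):=0$ otherwise. Then $\eta_x$ is $\frac2N$-Lipschitz and supported in $B_{2N}$, and $\eta_x=0$ for $x\notin\supp g_j$. For $a=fu_m\in F$, the operator
\[
\eta_x\pi_x(a)=\sum_{n\in B_{2N}}(h_jf)(n\cdot x)\,e_{n,n-m}
\]
belongs to $\B(\ell^2(B_{3N}))$, and $\Theta$ maps the function $x\mapsto\eta_x\pi_x(a)$ to $h_ja$.

Apply Corollary \ref{C:stair} at each point of $\supp g_j$. By continuity and compactness, there is a finite cover of $\supp g_j$ by open sets $\Omega\subseteq V_j$, with points $x_\Omega$, projections $p_{\Omega,i}$ and numbers $\beta_{\Omega,i}$ as in that corollary, such that
\[
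\Big\|\eta_x\pi_x(a)-\sum_i\beta_{\Omega,i}\,p_{\Omega,i}\pi_{x_\Omega}(a)p_{\Omega,i}\Big\|<2\ep\quad(x\in\Omega,\ a\in F).
\]
After refining, the cover splits into $d+1$ families of pairwise disjoint sets. Choose $0\le\zeta_\Omega\in\rC_c(\Omega)$ with $\sum_\Omega\zeta_\Omega\le1$, and with equality on $\supp g_j$. Let $\D_j:=\bigoplus_{\Omega,i}\B(p_{\Omega,i}\ell^2)$, and define
\[
\psi_j(a):=\big(p_{\Omega,i}\pi_{x_\Omega}(a)p_{\Omega,i}\big)_{\Omega,i},\qquad
\varphi_j\big((b_{\Omega,i})\big):=\Theta\Big(\sum_{\Omega,i}\beta_{\Omega,i}\,\zeta_\Omega\otimes b_{\Omega,i}\Big).
\]
Both maps are completely positive, and $\psi_j$ is unital. The map $\varphi_j$ has order zero on the summand of $\D_j$ given by each of the $d+1$ families. Moreover,
\begin{align}
\label{E:j}
\|\varphi_j\psi_j(a)-h_ja\|\le2\ep\quad(a\in F).
\end{align}

\smallskip
Finally, let $\psi:=\bigoplus_{j}\psi_j$ and $\varphi:=\sum_{j}\varphi_j$. The map $\psi$ is unital, and there are $(r+1)+\tau(d+1)$ colors. By \eqref{E:zero} and \eqref{E:j}, $\|\varphi\psi(a)-a\|\le2(\tau+1)\ep$ for $a\in F$. Since $\tau$ does not depend on $F$ or $\ep$, the theorem follows from Subsection \ref{SS:dr}.
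\end{proof}

\section{Higher rank case: more than higher rank BS semigroups}
\label{S:Rr}

In this section $r\ge2$. The times at which an orbit is close to $0$ form a union of disjoint convex polyhedra. We show that these polyhedra leave a large set uncovered. This gives thickness, and then the main results.

\subsection{Packings}

Let $\chi_v$ ($v\in S$) be finitely many nonzero linear functionals which span the dual of $\bR^r$ and add up to $0$. For $w\in(-\infty,\infty]^S$, put
\[
\Delta(w):=\{t\in\bR^r:\chi_v(t)<w_v\text{ for all }v\in S\}.
\]

\begin{defn}
A \textit{packing} is a family of such vectors $w$, any two distinct members of which satisfy
\begin{align}
\label{E:pack}
\sum_{v\in S}\min(w_v,w'_v)\le0 .
\end{align}
Its \textit{cells} are the nonempty sets $\Delta(w)$. Its \textit{residual set} is the closed set $Z:=\bR^r\setminus\bigcup_w\Delta(w)$.
\end{defn}

Suppose that \eqref{E:pack} holds, and that $\chi_v(t)\le\min(w_v,w'_v)$ for all $v$. Summing over $v$ shows that all these inequalities are equalities, and this determines $t$. Hence
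\begin{align}
\label{E:touch}
\text{$\Delta(w)$ and $\Delta(w')$ are disjoint, and their closures share at most one point.}
\end{align}
In particular, the cells are the components of $\bR^r\setminus Z$. Translates and positive dilates of residual sets are again residual sets. We write $Z^{(s)}:=\{t:\dist(t,Z)<s\}$.

\begin{lem}
\label{L:escape}
Let $Z$ be a residual set, and let $E\subset\bR^r$ be a finite set which meets $Z$. Then for every $s>0$ there is $t\in Z$ with $\dist(t,E)=s$.
\end{lem}

\begin{proof}
Since $r\ge2$, there is a linear functional $\mu$ which is not a multiple of any $\chi_v$. Let $t$ maximize $\mu$ on the compact set $\{t\in Z:\dist(t,E)\le s\}$. Suppose that $\dist(t,E)<s$. Then the part of a small ball around $t$ on which $\mu>\mu(t)$ misses $Z$. So this half-ball lies in a single cell $\Delta(w)$. As $t\in\ol{\Delta(w)}\setminus\Delta(w)$, we have $\chi_v(t)=w_v$ for some $v$. Thus $\chi_v<\chi_v(t)$ on the half-ball. This makes $\chi_v$ a negative multiple of $\mu$, a contradiction.
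\end{proof}

The next lemma is a uniform analogue, for our cells, of the classical fact that the discs of a nontrivial full packing of a disc have infinite total perimeter (\cite{Wes60}).

\begin{lem}
\label{L:pack}
For every $C>0$ there is $L_0$ such that
\[
\vol\big(Z^{(1)}\cap[-L,L]^r\big)\ge CL^{r-1}
\]
for all $L\ge L_0$ and all residual sets $Z$ containing $0$.
\end{lem}

\begin{proof}
Suppose not. After rescaling, there are residual sets $Z_j\ni0$, numbers $s_j\to0$ and a constant $C'$ such that
\begin{align}
\label{E:thin}
\vol\big(Z_j^{(s_j)}\cap[-3,3]^r\big)\le C's_j .
\end{align}
Passing to a subsequence, we may assume that $\dist(\cdot,Z_j)\to\dist(\cdot,Z)$ locally uniformly, for some closed set $Z\ni0$. Let $Q:=(-1,1)^r$, and let $\epsilon_1,\ldots,\epsilon_r$ be the standard basis.

\smallskip
\textit{Step 1: for each $i$, almost every line parallel to $\epsilon_i$ meets $Z\cap Q$ in a finite set.} Fix $0<s<1$ and $j$ with $2s_j\le s$. Let $G_i$ be the set of $t\in Q$ for which the segment $t+[-s,s]\epsilon_i$ meets $Z_j$. If $t\in Q$ lies in no $G_i$, then the $r$ segments through $t$ lie in a single cell. So does their convex hull, which contains $t+[-s/r,s/r]^r$. Therefore $Z_j^{(s/r)}\cap Q\subseteq\bigcup_iG_i$.

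On a line parallel to $\epsilon_i$, take a maximal $2s_j$-separated subset of $Z_j\cap[-2,2]^r$, say with $\nu$ points. On this line, $Z_j^{(s_j)}\cap[-3,3]^r$ has length at least $2s_j\nu$, while $G_i$ has length at most $(2s+4s_j)\nu\le4s\nu$. By Fubini's theorem and \eqref{E:thin}, $\vol G_i\le2C's$. Letting $j\to\infty$, Fatou's lemma gives
\[
\vol\big(Z^{(s/r)}\cap Q\big)\le2rC's\quad(0<s<1).
\]
If a line contains $\nu$ points of $Z\cap Q$, then it meets $Z^{(s/r)}\cap Q$ in length at least $2\nu s/r$ for all small $s$. So the claim follows from Fatou's lemma as $s\to0$.

\smallskip
\textit{Step 2: the components of $\bR^r\setminus Z$ are of the form $\Delta(w)$, and any two of them satisfy \eqref{E:touch}.} Let $t\notin Z$. For large $j$, a fixed ball around $t$ lies in a cell $\Delta(w^j)$ of the $j$-th packing. Along a subsequence, $w^j\to w\in(-\infty,\infty]^S$, and $t\in\Delta(w)$. Each compact subset of $\Delta(w)$ eventually lies in $\Delta(w^j)$. So $\Delta(w)\cap Z=\mt$.

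Suppose that $t'\in\ol{\Delta(w)}\setminus Z$. Then a fixed ball around $t'$ eventually misses $Z_j$ and meets $\Delta(w^j)$. So it lies in $\Delta(w^j)$, and therefore $t'\in\Delta(w)$. Thus $\Delta(w)$ is the component of $t$.

Given two distinct components, carry this out along a common subsequence. The two approximating cells are eventually distinct, so \eqref{E:pack} holds in the limit. This implies \eqref{E:touch}.

\smallskip
\textit{Step 3: a contradiction.} Suppose that a line meets $Z\cap Q$ in a finite set, and let $t$ belong to this set. The two short open segments of the line adjacent to $t$ lie in components of $\bR^r\setminus Z$. These components are distinct, by convexity, and $t$ lies in both closures. By Step 2, only countably many points of $\bR^r$ lie in the closures of two components. Since $r\ge2$, Step 1 shows that, for each $i$, almost every line parallel to $\epsilon_i$ misses $Z\cap Q$ altogether.

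In particular, some component $\Delta(w)$ meets $Q$. It does not contain $0$. So its boundary meets $Q$, and hence $Z\cap Q$ contains a nonempty relatively open piece of a hyperplane. For some $i$, the lines parallel to $\epsilon_i$ through this piece form a set of positive measure. This is a contradiction.
\end{proof}

\subsection{Thickness of arithmetic pairs}

\begin{prop}
\label{P:thick}
For an arithmetic pair of rank $r\ge2$, the action of $\bZ^r$ on $X$ is thick.
\end{prop}

\begin{proof}
For $\delta>0$, let $O_\delta\subseteq X$ be the image of $\{y\in K_S:|y_v|_v<\delta\text{ for all }v\in S\}$. These open sets form a neighborhood base at $0$.

Let $z\in X$. To each lift $y\in K_S$ of $z$, associate the vector $w(y)$ with $w_v(y):=\log\delta-\log|y_v|_v$. For $n\in\bZ^r$, we have $n\cdot z\in O_\delta$ if and only if $n\in\Delta(w(y))$ for some lift $y$. If $y\ne y'$ are lifts, then $0\ne y-y'\in\mathfrak a$. By (A2), there is a constant $c>0$ such that
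\[
c\le\prod_{v\in S}|y_v-y'_v|_v\le(4\delta)^{|S|}\exp\Big(-\sum_{v\in S}\min(w_v(y),w_v(y'))\Big).
\]
So, for all small $\delta$ and independently of $z$,
\[
\sum_{v\in S}\min(w_v(y),w_v(y'))<-\sum_{v\in S}\|\chi_v\| .
\]
Thus the $w(y)$'s form a packing, and points in distinct cells are more than $1$ apart. Let $Z_z$ be its residual set. Then
\[
Z_z\cap\bZ^r=\{n:n\cdot z\notin O_\delta\}.
\]
If no vertex of a unit lattice cube lies in $Z_z$, then all its vertices lie in one cell, and so does the cube. Hence every point of $Z_z$ is within distance $1$ of $Z_z\cap\bZ^r$.

Now let $U\subseteq X$ be nonempty and open. The points whose orbits miss $U$ form a proper closed invariant set. By Theorem \ref{T:FB} and (A1), this set is contained in $P:=X[b]$ for some integer $b\ge1$. Let $O\supseteq P$ be open. By compactness, we can fix $\delta$ as above, so small that $bx\in O_\delta$ implies $x\in O$. The compact set $\{x:bx\notin O_\delta\}$ is disjoint from $P$. So it is contained in $B_{R_1}\cdot U$ for some $R_1$. Consequently, for every $x\in X$,
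\begin{align}
\label{E:near}
\text{each point of $Z_{bx}^{(1)}$ is within distance $R_1+2$ of some $n\in\bZ^r$ with $n\cdot x\in U$.}
\end{align}

Let $E\subset\bZ^r$ be finite with $E\cdot x\not\subseteq O$. Then $E$ meets $Z_{bx}$. By Lemma \ref{L:escape}, there is $t\in Z_{bx}$ with $\dist(t,E)=L/2$. If $L>4(R_1+2)$, then every lattice point within distance $R_1+2$ of the cube $t+[-L/4,L/4]^r$ lies in $(E+B_L)\setminus E$. So \eqref{E:near} gives
\[
\big|\{n\in(E+B_L)\setminus E:n\cdot x\in U\}\big|\ge(2R_1+4)^{-r}\vol\big(Z_{bx}^{(1)}\cap(t+[-L/4,L/4]^r)\big).
\]
By Lemma \ref{L:pack}, the right hand side divided by $L^{r-1}$ tends to infinity with $L$, uniformly in $x$ and $E$.
\end{proof}

\subsection{The main results}

\begin{thm}
\label{T:main}
Let $(\R,\Gamma)$ be an arithmetic pair of rank $r\ge1$. Then $\ca(\R\rtimes\Gamma)$ has finite decomposition rank if and only if $r\ge2$. In that case,
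\[
\dr\ca(\R\rtimes\Gamma)\le r+6^r\big([K:\bQ]+1\big)^2 .
\]
\end{thm}

\begin{proof}
The case $r=1$ is Proposition \ref{P:rank1}. For $r\ge2$, Theorem \ref{T:crit} applies by (A1), (A3) and Proposition \ref{P:thick}.
\end{proof}

\begin{thm}
\label{T:BS}
Let $\fm=(m_1,\ldots,m_{\mathsf k})$ consist of positive integers. The following statements are equivalent:
\begin{itemize}
\item[(i)] $\O_{\Lm}$ has finite decomposition rank.
\item[(ii)] No quotient of $\O_{\Lm}$ contains an infinite projection.
\item[(iii)] $\Gamma_\fm$ does not have rank $1$. That is, either all $m_i$'s equal $1$, or two of them are multiplicatively independent.
\end{itemize}
\end{thm}

\begin{proof}
(i)$\Rightarrow$(ii) was recalled in Subsection \ref{SS:dr}. (ii)$\Rightarrow$(iii) follows from \eqref{E:split} and the proof of Proposition \ref{P:rank1}. For (iii)$\Rightarrow$(i), note that $\O_{\Lm}\cong\rC(\bT^{\mathsf k+1})$ if $\Gamma_\fm$ is trivial. Otherwise, combine \eqref{E:split} with Theorem \ref{T:main}.
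\end{proof}

\begin{eg}[\textsf{The $\times p,\times q$ group}]
\label{eg:pq}
Let $p,q\ge2$ be multiplicatively independent. Then
\[
\dr\O_{\Lambda((1,1),(p,q))}=\dr\ca(\bZ[\tfrac1{pq}]\rtimes\bZ^2)\le146 .
\]
This group is finitely presented by \eqref{E:G}. It has exponential growth, since it contains $\BS(1,pq)=\bZ[\frac1{pq}]\rtimes\langle pq\rangle$. That subgroup is normal with quotient $\bZ$, and its C*-algebra has infinite decomposition rank by Proposition \ref{P:rank1}.
\end{eg}

\begin{eg}[\textsf{A polycyclic group}]
\label{eg:poly}
Let $\vartheta=2\cos(2\pi/7)$, a root of $x^3+x^2-2x-1$. The totally real cubic field $\bQ(\vartheta)$ has ring of integers $\R=\bZ[\vartheta]$, in which $\vartheta$ and $1+\vartheta$ are multiplicatively independent units. No conjugate of $\vartheta$ has absolute value $1$. So no nontrivial power of $\vartheta$ is rational, and each such power generates the field. Hence $\R$ and $\Gamma=\langle\vartheta,1+\vartheta\rangle$ form an arithmetic pair of rank $2$. The group $\R\rtimes\Gamma\cong\bZ^3\rtimes\bZ^2$ is polycyclic of exponential growth, and
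\[
\dr\ca(\bZ^3\rtimes\bZ^2)\le578 .
\]
\end{eg}

\begin{cor}
There are torsion-free finitely presented groups of exponential growth, including polycyclic ones, whose C*-algebras have finite decomposition rank. In particular, finite decomposition rank does not characterize virtual nilpotence among finitely generated groups. It also does not pass to finitely generated normal subgroups.
\end{cor}

\begin{proof}
This follows from Examples \ref{eg:pq} and \ref{eg:poly}, as finitely generated virtually nilpotent groups have polynomial growth.
\end{proof}

\begin{rem}
Two remarks are in order.
\begin{enumerate}
\item We have made no attempt to optimize the bounds, and the exact decomposition ranks are not determined here.
\item The assumption $r\ge2$ is used in two ways. Theorem \ref{T:FB} says that an orbit visits $U$ within bounded time whenever it is away from a finite set. Lemmas \ref{L:escape} and \ref{L:pack} say that an orbit which leaves a neighborhood of this finite set once must leave a smaller one many times. The orbit in Proposition \ref{P:rank1} shows that the latter fails in rank 1. Neither ingredient requires any information about invariant measures, which is why Theorem \ref{T:BS} does not depend on Furstenberg's conjecture.
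\end{enumerate}
\end{rem}

\end{document}
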